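\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\MM}{\mathbb M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathbf F}
\newcommand{\p}{\mathbf p}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[CMCs without Scalar Curvature Assumptions]{Constant Mean Curvature Hypersurfaces in Asymptotically Flat and Asymptotically Hyperbolic Manifolds without Scalar Curvature Assumptions}
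\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of X. Zhou: for every $c>0$, every complete asymptotically flat manifold without boundary of dimension $3\le n+1\le 7$ contains a closed, almost-embedded hypersurface of constant mean curvature $c$. Mazurowski and Zhu had proved this in dimension three for non-negative scalar curvature. The same conclusion holds in asymptotically hyperbolic manifolds for every $c>n$, and in all higher dimensions if a singular set of dimension at most $n-7$ is allowed. There is also a free boundary version. When the mountain pass value equals that of the model space, we obtain infinitely many such hypersurfaces. The proof combines energy quantization at infinity with min-max over families of necklaces of $2^j$ balls.
\end{abstract}

\maketitle

\section{Introduction}

The min-max method of Almgren \cite{Alm}, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} produces a minimal hypersurface in every closed Riemannian manifold of dimension $3\le n+1\le7$. X. Zhou and J. J. Zhu \cite{ZZ} carried the method over to the functional
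\[
A^c(\Omega)=\operatorname{Area}(\bd\Omega)-c\operatorname{Vol}(\Omega).
\]
For each $c>0$ they found a closed, almost-embedded hypersurface of constant mean curvature (CMC) $c$ in every such manifold. Here the mean curvature is the sum of the principal curvatures, and \emph{almost-embedded} means that sheets may touch but do not cross. Dey \cite{Dey} extended their theory to higher dimensions.

In a non-compact manifold a min-max sequence can escape to infinity. X. Zhou \cite[Page 2711]{ZhouICM} nevertheless proposed the following.

\begin{conjecture}[X. Zhou]\label{conj}
In low dimensions, every asymptotically flat manifold contains a closed hypersurface of constant mean curvature $c$, for every $c>0$.
\end{conjecture}

\begin{rem}
As observed in \cite{MZ}, Brendle's uniqueness theorem in the Schwarzschild manifold \cite{Brendle} shows that one must either assume that there is no boundary or allow free boundary hypersurfaces.
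\end{rem}

Earlier work on the conjecture is based on the \emph{mountain pass value}
\[
\omega_c(M)=\inf_{\{\Omega_t\}}\ \sup_{t\in[0,1]}A^c(\Omega_t).
\]
We take the infimum over all \emph{mountain pass paths}. These are the $\F$-continuous paths (see Section \ref{sec:approx}) that stay in a compact set and satisfy $\Omega_0=\emptyset$ and $A^c(\Omega_1)<0$. Balls near infinity show that $\omega_c(M)\le\omega_c(\R^{n+1})$. In dimension three, Mazurowski \cite{Maz} proved that the desired surface exists if this inequality is strict. Mazurowski and Jintian Zhu then used inverse mean curvature flow to deduce the strict inequality from a scalar curvature bound, unless the end is exactly that of the model space. This gave the following result.

\begin{theorem}[{\cite[Theorems 1.3 and 1.6]{MZ}}]\label{thm:MZ}
Let $(M^3,g)$ be complete, possibly with boundary. Suppose that $M$ is asymptotically flat with non-negative scalar curvature and $c>0$, or asymptotically hyperbolic with scalar curvature at least $-6$ and $c>2$. Then $M$ contains a compact, almost-embedded, free boundary surface of constant mean curvature $c$.
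\end{theorem}

To our knowledge this is the best previous result on Conjecture \ref{conj}. For related min-max constructions in other non-compact settings, see \cite{Stryker,CDLZZ}.

\subsection{Main theorem and its proof}
We prove Conjecture \ref{conj} in full. Let $n\ge2$, and let $(\MM,\bar g)$ be the simply connected $(n+1)$-dimensional space of constant curvature $\kappa\in\{0,-1\}$. Thus $\bar g=dr^2+\sn^2(r)\,g_{\Sp^n}$, where $\sn r=r$ if $\kappa=0$ and $\sn r=\sinh r$ if $\kappa=-1$. We write $\cs=\sn'$.

\begin{definition}\label{def:AF}
Let $(M^{n+1},g)$ be smooth, connected and complete, with compact and possibly empty boundary. We call $M$ \emph{asymptotically flat} ($\kappa=0$) or \emph{asymptotically hyperbolic} ($\kappa=-1$) if
\begin{itemize}
\item[(c1)] the complement of some compact set consists of $m\ge1$ ends, each identified with $\{r>r_0\}\subset\MM$;
\item[(c2)] $|g-\bar g|+|\bar\nabla g|+|\bar\nabla^2g|\to0$ as $r\to\infty$;
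\item[(c3)] the sectional curvatures satisfy $|\sec_g-\kappa|=o(1/\sn r)$ as $r\to\infty$.
\end{itemize}
\end{definition}

These conditions are weaker than the customary ones. For example, the definitions in \cite{MZ} give $|\sec_g|=o(r^{-2})$ and $|\sec_g+1|=O(e^{-3r})$ respectively.

\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$ be asymptotically flat without boundary, and let $c>0$.
\begin{itemize}
\item If $3\le n+1\le7$, then there is a non-empty bounded open set in $M$ whose boundary is a smooth, closed, almost-embedded hypersurface of constant mean curvature $c$ with respect to the outward normal.
\item If $n+1\ge8$, then $M$ contains a compact hypersurface of constant mean curvature $c$ which is smooth and almost-embedded outside a closed set of Hausdorff dimension at most $n-7$.
\end{itemize}
\end{theorem}

We do not try to establish the strict inequality. Instead we show that its failure produces many solutions.

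\begin{theorem}\label{thm:infinite}
If moreover $\omega_c(M)=\omega_c(\R^{n+1})$, then $M$ contains infinitely many hypersurfaces as in Theorem \ref{thm:main}.
\end{theorem}

Here is an outline of the argument. Write $\omega=\omega_c(\R^{n+1})$. We truncate two copies of $M$ at radius $R$, glue them into one large flat torus, and do min-max in the resulting closed manifold. The part of a critical set that drifts away from both copies as $R\to\infty$ carries an integer multiple of $\omega$. It is therefore enough to find a min-max value that stays away from $\omega\Z$. If $\omega_c(M)<\omega$, the mountain pass value has this property.

Suppose that $\omega_c(M)=\omega$. Then either there are CMC spheres arbitrarily far out, or a single bubble at any distant point costs strictly more than $\omega$. In the second case we use a $(2k+n)$-parameter family of \emph{necklaces}, by which we mean unions of $k$ balls whose centers lie on a circle. Once the circle has shrunk to a length comparable to $k$, the balls overlap and the energy drops. So the family never has to approach the compact part of $M$, and its energy is at most $k\omega+o(1)$ as $k\to\infty$. When $k$ is a power of two, a mod $2$ intersection argument shows that its min-max value exceeds $k\omega$ by an amount independent of $R$. The second copy of $M$ prevents the necklaces from being pulled off through the torus.

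Several ingredients have precedents. The use of many bubbles to get past a loss of compactness is due to Bahri--Coron \cite{BC} and Bahri--Lions \cite{BL}. Rings of bubbles and chains of spheres occur in \cite{WY,BM}. The energy of one bubble is a version of the reduced functional in \cite{Ye,PX}, and we study it by the penalization method of \cite{White,CL}. The quantization argument follows the proof of Alexandrov's theorem by Montiel--Ros \cite{MR} and its refinements in \cite{DM,JN}. The cycle of configurations in Section \ref{sec:config} is classical; compare \cite{Gromov,KHA}.

\subsection{Generalizations to asymptotically hyperbolic manifolds and to manifolds with boundary}
The proof treats the two model geometries together.

\begin{theorem}\label{thm:hyp}
Theorems \ref{thm:main} and \ref{thm:infinite} hold for asymptotically hyperbolic manifolds without boundary and every $c>n$, with $\mathbb H^{n+1}$ in place of $\R^{n+1}$.
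\end{theorem}

The range $c>n$ is optimal already in $\mathbb H^{n+1}$. Using the same free boundary min-max theory as \cite{MZ}, quoted below as Theorem \ref{thm:SWZ}, we also obtain the following.

\begin{theorem}\label{thm:boundary}
Let $3\le n+1\le7$ and let $(M^{n+1},g)$ have non-empty boundary. Suppose that $M$ is asymptotically flat and $c>0$, or asymptotically hyperbolic and $c>n$. Then $M$ contains a compact, almost-embedded, free boundary hypersurface of constant mean curvature $c$.
\end{theorem}

\begin{rem}
As in Theorem \ref{thm:MZ}, the free boundary may be empty. In Theorem \ref{thm:boundary}, and when $n+1\ge8$, we do not claim that the mean curvature vector points to the bounded side. Condition (c3) is used only in \eqref{eq:keps}, and we do not know whether it can be dropped.
\end{rem}

\subsection{Organization of the paper}
Section 2 introduces the compact approximations of $M$ and estimates the energy of bubbles near infinity. Section 3 constructs the necklaces and bounds their min-max value. Section 4 proves energy quantization and the main theorems. The appendix contains two lemmas on null sets.

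\section{Bubbles in an asymptotically flat or hyperbolic end}

From now on $M$ is as in Definition \ref{def:AF} and $c>n\sqrt{-\kappa}$. A boundary is allowed in Sections 2 and 3. In this section we define the energy $e(p)$ of a bubble at a distant point $p$, and show that these energies add up to a lower bound for $A^c$.

\subsection{The model space and the compact approximations}\label{sec:approx}
We write $|E|$ for the volume of $E$ and $P(E)$ for its perimeter in the interior of the ambient manifold. The space of Caccioppoli sets in a compact manifold $N$ is $\mathcal C(N)$. Flat convergence in $\mathcal C(N)$ is $L^1$ convergence, and $\F$-convergence requires in addition that the boundaries converge as varifolds. By Reshetnyak's theorem, $\F$-convergence is equivalent to $L^1$ convergence together with convergence of the perimeters. It does not depend on the metric.

We denote $\bar g$-balls by $D_t(p)$, and geodesic balls of the actual metric by $B_t(p)$. Let $\alpha(t)$ and $v(t)$ be the perimeter and the volume of a ball of radius $t$ in $\MM$. Define $r_c$, $a$ and $\omega$ by
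\[
n\cs r_c=c\sn r_c,\qquad a(t)=\alpha(t)-cv(t),\qquad \omega=a(r_c).
\]
Since $a'=\alpha\,(n\cs/\sn-c)$, the function $a$ increases strictly from $0$ to $\omega$ on $[0,r_c]$ and then decreases strictly to $-\infty$. The isoperimetric theorem in $\MM$ says that
\begin{equation}\label{eq:iso}
A^c_{\bar g}(E)\ge a(t)\quad\text{if }|E|_{\bar g}=v(t),
\end{equation}
with equality only for balls. Hence $\omega=\omega_c(\MM)$. Concentric balls far out in an end give $\omega_c(M)\le\omega$.

Besides polar coordinates $(r,\theta)$ on $\MM$, we use the global coordinates $(y,w,z)\in\R^{n-1}\times\R\times\R$ defined by
\begin{equation}\label{eq:coord}
\sn(r)\,\theta=\Big(\sn|y|\,\frac y{|y|},\ \cs|y|\sn w,\ \cs|y|\cs w\sn z\Big).
\end{equation}
They are Cartesian if $\kappa=0$. If $\kappa=-1$, then
\[
\bar g=g_{\mathbb H^{n-1}}+\cosh^2|y|\,(dw^2+\cosh^2w\,dz^2),
\]
where $y$ are normal coordinates on $\mathbb H^{n-1}$. In both cases $\bar g\ge|dy|^2+dw^2+dz^2$, and translations and reflections in $z$ are isometries.

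Let $\hat M=M\sqcup M$, and let $\hat M_\rho$ be obtained from $\hat M$ by deleting $\{r>\rho\}$ from each end. For large $R$, choose a closed connected $(n+1)$-manifold $(Q,\bar g)$ of constant curvature $\kappa$ with injectivity radius greater than $100mR$. For $\kappa=0$ take a torus. For $\kappa=-1$ take a suitable finite cover of a closed hyperbolic manifold, which exists by \cite{Borel} and residual finiteness. Identify a ball of radius $100mR$ in $Q$ with the corresponding ball about the origin of $\MM$, and let $o_i=(0,0,10Ri)$.

Remove the balls $D_R(o_i)$, $0\le i<2m$, and glue in $\hat M_R$ along its $2m$ ends. This gives a compact manifold $N_R$. One end of the first copy of $M$ is attached at $o_0$ by its given chart. The same end of the second copy is attached at $o_1$ by that chart followed by the reflection $z\mapsto10R-z$. The remaining ends are attached by translations. Extend $r$ to $N_R$ as the $\bar g$-distance to $\{o_0,\dots,o_{2m-1}\}$, with $r=r_0$ on $\hat M_{r_0}$.

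Fix a smooth $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Let $g_R=g$ on $\hat M_R$, and $g_R=\bar g+\chi(r-R)(g-\bar g)$ elsewhere. We equip $N_R$ with one of the metrics
\[
g_{R,\delta}=e^{2\delta\psi}g_R,\qquad \psi=\chi\big(\dist_{\bar g}(\cdot,o_{-1})-R\big),\qquad 0\le\delta\le1/R.
\]
The parameter $\delta$ changes the metric only in a remote ball, and is not needed until Section \ref{sec:solutions}. All estimates are uniform in $\delta$. We will use the following properties.
\begin{itemize}
\item[(N1)] The set $\{r\le R\}$ is isometric to $\hat M_R$. The metric equals $\bar g$ on $D_{3R}(o_0)\setminus D_{R+1}(o_0)$. The set $\{r>\rho\}$ is connected for $r_0\le\rho\le R$.
\item[(N2)] $\|g_{R,\delta}-\bar g\|_{C^2(\{r\ge\rho\})}\to0$ as $\rho,R\to\infty$.
\item[(N3)] There are $c_I,v_0>0$, independent of $R$, such that $P(E)\ge c_I|E|^{\frac n{n+1}}$ whenever $|E|\le v_0$.
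\end{itemize}
To get (N3), sum the relative isoperimetric inequality over a cover of bounded overlap by charts that are uniformly bi-Lipschitz to balls or half-balls.

\subsection{A single bubble}
Let $D=D_{2r_c}\subset\MM$ be centered at the origin, and let $d\theta$ be the invariant probability measure on $\Sp^n$. Define
\[
\sigma(E)=|E\cap D|_{\bar g}-v(r_c),\qquad b(E)=\int_{E\cap D}\theta\;d\mathrm{vol}_{\bar g}.
\]
For small $u\in C^1(\Sp^n)$ let $D[u]=\{(r,\theta):v(r)<v(r_c)+u(\theta)\}$. Then
\begin{equation}\label{eq:moments}
\sigma(D[u])=\int u\,d\theta,\qquad b(D[u])=\int u\,\theta\,d\theta.
\end{equation}
Let $W$ be the space of those $u\in C^1(\Sp^n)$ for which both integrals vanish.

Fix $K\ge1$ such that $a(t)+K|v(t)-v(r_c)|>\omega$ for all $t\in[0,2r_c]\setminus\{r_c\}$. For a smooth metric $\gamma$ on $\overline{D_{3r_c}}$ and a number $s$, put
\[
\E_{\gamma,s}(E)=A^c_\gamma(E)+K|\sigma(E)-s|+K|b(E)|,\qquad E\subset D.
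\]
Convergence of metrics is always understood in $C^2$.

\begin{lemma}\label{lem:stable}
If $\gamma_i\to\bar g$, $s_i\to0$ and $\limsup\E_{\gamma_i,s_i}(E_i)\le\omega$, then $E_i\to D_{r_c}$ in $L^1$.
\end{lemma}

\begin{proof}
The perimeters are bounded, and any subsequential limit $E$ satisfies $\E_{\bar g,0}(E)\le\omega$. By \eqref{eq:iso} and the choice of $K$, the set $E$ is a ball of radius $r_c$ with $b(E)=0$. Suppose that its center lies at positive distance from the origin, in the direction $\theta_0$. Then the mirror image of $E\cap\{\theta\cdot\theta_0<0\}$ is a subset of $E\cap\{\theta\cdot\theta_0>0\}$ of strictly smaller volume. This gives $b(E)\cdot\theta_0>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:minimizer}
There is $\eps_0\in(0,v(r_c))$ such that the following holds whenever $\|\gamma-\bar g\|_{C^2}\le\eps_0$ and $|s|\le\eps_0$.
\begin{itemize}
\item[(i)] $\E_{\gamma,s}$ has a unique minimizer $E_{\gamma,s}$. It has the form $D[s+\varphi]$ with $\varphi\in W$, and $t\mapsto A^c_\gamma(D[s+t\varphi])$ is convex on $[0,1]$.
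\item[(ii)] $E_{\gamma,s}$ is $\F$-continuous in $(\gamma,s)$. The minimum $I_\gamma(s)=A^c_\gamma(E_{\gamma,s})$ is continuous in $(\gamma,s)$ and strictly concave in $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Psi_\gamma(u)=A^c_\gamma(D[u])=\int G_\gamma(\theta,u,\nabla u)\,d\theta$. The integrand and its first two derivatives in $(u,\nabla u)$ depend continuously on $\gamma$. The first variation of $\Psi_{\bar g}$ at $0$ vanishes, and the second variation is a positive multiple of $\int(|\nabla u|^2-nu^2)\,d\theta$. This form is negative on constants. It is $H^1$-coercive on $W$, where $\int|\nabla u|^2\ge2(n+1)\int u^2$. Hence there is $\eps_1>0$ such that, for $\|\gamma-\bar g\|_{C^2}\le\eps_1$ and on the set $\{\|u\|_{C^1}\le3\eps_1\}$:
\begin{itemize}
\item[(a)] $\Psi_\gamma$ is strictly convex in the directions of $W$;
\item[(b)] $\Psi_\gamma$ is strictly concave in the direction of the constants;
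\item[(c)] $|d\Psi_\gamma(u)[\ell]|\le\frac12\big(|\int\ell\,d\theta|+|\int\ell\,\theta\,d\theta|\big)$ for every affine function $\ell$ of $\theta$.
\end{itemize}

A minimizer $E$ exists by the direct method. For $\gamma$ close to $\bar g$, the spheres $\bd D_t$ with $2r_c\le t\le3r_c$ are mean convex, so $P_\gamma(E'\cap D)\le P_\gamma(E')$ for every $E'\Subset D_{3r_c}$. The other terms of $\E_{\gamma,s}$ are Lipschitz in $L^1$. Comparing $E$ with $E'\cap D$ gives
\[
P_\gamma(E)\le P_\gamma(E')+C|E\triangle E'|\qquad\text{for all }E'\Subset D_{3r_c},
\]
with $C$ independent of $\gamma$ and $s$. As $(\gamma,s)\to(\bar g,0)$ we have $\E_{\gamma,s}(D[s])\to\omega$, so Lemma \ref{lem:stable} gives $E\to D_{r_c}$ in $L^1$. Uniform almost minimizers of perimeter which converge in $L^1$ to a smooth domain converge to it in $C^1$; see \cite[Chapter 26]{Maggi}, and \cite{DS} for variable coefficients. So if $\eps_0\le\eps_1$ is small, every minimizer has the form $D[s+\varphi+\ell]$, where $\varphi\in W$, $\ell$ is affine, and both have $C^1$ norm at most $\eps_1$.

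By (c), deleting a non-zero $\ell$ would decrease $\E_{\gamma,s}$. Thus $\ell=0$, and
\[
I_\gamma(s)=\min\{\Psi_\gamma(s+\varphi):\varphi\in W,\ \|\varphi\|_{C^1}\le\eps_1\}.
\]
Now (a) gives (i). The formula shows that $I$ is continuous, and by (b) it is strictly concave in $s$. Finally, let $(\gamma_i,s_i)\to(\gamma,s)$. Lower semicontinuity and uniqueness give $E_{\gamma_i,s_i}\to E_{\gamma,s}$ in $L^1$, and the perimeters converge because $I$ is continuous.
\end{proof}

Let $s(\gamma)$ be the unique maximum point of $I_\gamma$ on $[-\eps_0,\eps_0]$, and let $e(\gamma)=I_\gamma(s(\gamma))$. Both are continuous in $\gamma$. By \eqref{eq:iso} we have $E_{\bar g,s}=D[s]$, so $s(\bar g)=0$ and $e(\bar g)=\omega$.

Fix a large $\rho_1$, and let $p$ be a point of $M$ or of $N_R$ with $r(p)\ge\rho_1$. We apply the above to the metric on $D_{3r_c}(p)$, which we identify with $D_{3r_c}$ by a $\bar g$-isometry. Since the construction is rotation invariant, this defines
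\[
\sigma_p(E)\in\R,\qquad b_p(E)\in T_pN_R,\qquad s(p),\qquad e(p),\qquad \E_p=\E_{\gamma,s(\gamma)}.
\]
The first four depend continuously on $p$, and on $E$ in the flat topology. We have $\min\E_p=e(p)$, and $(s(p),e(p))\to(0,\omega)$ as $r(p),R\to\infty$. The quantities defined in $M$ and in $N_R$ agree where $r(p)\le R-3r_c$.

\begin{lemma}\label{lem:dichotomy}
Suppose that $\omega_c(M)=\omega$. If $p\in M$ and $r(p)$ is large, then $e(p)\ge\omega$. If equality holds, then $D_{2r_c}(p)$ contains a domain bounded by a smooth embedded sphere of constant mean curvature $c$.
\end{lemma}

\begin{proof}
Fix $T>2r_c$ with $a(T)<0$, and write $E_{\gamma,\pm\eps_0}=D[\pm\eps_0+\varphi_\pm]$. We form a path centered at $p$ from five pieces:
\begin{enumerate}
\item concentric $\bar g$-balls from $\emptyset$ to $D[-\eps_0]$;
\item $D[-\eps_0+t\varphi_-]$, with $t$ going from $0$ to $1$;
\item $E_{\gamma,s}$, with $s$ going from $-\eps_0$ to $\eps_0$;
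\item $D[\eps_0+t\varphi_+]$, with $t$ going from $1$ to $0$;
\item concentric $\bar g$-balls from $D[\eps_0]$ to $D_T(p)$.
\end{enumerate}
For large $r(p)$ this is a mountain pass path, and $A^c<\omega$ on (1) and (5). Since $I_\gamma(\pm\eps_0)\le A^c(D[\pm\eps_0])$, convexity gives $A^c<\omega$ on (2) and (4) as well. As $\omega_c(M)=\omega$, the maximum $e(p)$ on (3) is at least $\omega$.

If $e(p)=\omega$, then the path attains its maximum only at $E=E_{\gamma,s(p)}$. Suppose that $A^c$ has negative first variation at $E$ along some compactly supported vector field. The first variation is $\F$-continuous, so flowing the whole path for a short time pushes its maximum below $\omega$. This is impossible. Thus the $C^1$ graph $\bd E$ solves $H=c$ weakly, and it is smooth by elliptic regularity.
\end{proof}

\subsection{Several bubbles}
For a finite set $\p\subset\{r\ge\rho_1\}$ and $\Omega\in\mathcal C(N_R)$, put
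\[
\mu(\Omega,\p)=\Big|\Omega\setminus\bigcup_{p\in\p}D_{3r_c/2}(p)\Big|.
\]
The next lemma is proved by a standard truncation argument.

\begin{lemma}\label{lem:several}
There is $\mu_0>0$, independent of $R$, with the following property. Suppose that the points of $\p$ are at mutual $\bar g$-distance at least $6r_c$, that $\mu(\Omega,\p)\le\mu_0$, and that $\sigma_p(\Omega)=s(p)$ and $b_p(\Omega)=0$ for all $p\in\p$. Then there are sets $E_p\subset\Omega\cap D_{2r_c}(p)$ such that
\begin{equation}\label{eq:several}
A^c(\Omega)\ge\sum_{p\in\p}\E_p(E_p)+\Big|\Omega\setminus\bigcup_{p\in\p}E_p\Big|.
\end{equation}
\end{lemma}

\begin{proof}
For $\frac32r_c<t<2r_c$ let $U_t=\bigcup_pD_t(p)$ and $V(t)=|\Omega\setminus U_t|\le\mu_0$. Take $\mu_0\le v_0$. By the coarea formula and (N3), for almost every $t$,
\[
P(\Omega)+4|V'(t)|\ge P(\Omega\cap U_t)+P(\Omega\setminus U_t)\ge P(\Omega\cap U_t)+c_IV(t)^{\frac n{n+1}}.
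\]
If $4|V'|>\frac12c_IV^{n/(n+1)}$ almost everywhere, then $V^{1/(n+1)}$ is positive and decreases at a definite rate on the whole interval. This is impossible for small $\mu_0$. So for some $t$, the sets $E_p=\Omega\cap D_t(p)$ satisfy
\[
P(\Omega)\ge\sum_pP(E_p)+\tfrac12c_IV(t)^{\frac n{n+1}}.
\]
The conditions on $\sigma_p(\Omega)$ and $b_p(\Omega)$ give
\[
\sum_p\E_p(E_p)\le\sum_pP(E_p)-c|\Omega|+(c+4K)V(t).
\]
It remains to take $\mu_0$ so small that $\frac12c_I\mu_0^{-1/(n+1)}\ge c+4K+1$.
\end{proof}

\section{Sweep-out by necklaces}

This section is devoted to the following proposition. By a \emph{cube} we mean a space homeomorphic to $[0,1]^d$ for some $d\ge1$.

\begin{proposition}\label{prop:necklace}
Suppose that $e>\omega$ outside a compact subset of $M$. For every $\eps>0$ there are an integer $k\ge2$ and a number $\beta>0$ with the following property. For all large $R$ there are a cube $X$ and an $\F$-continuous map $\Phi_0\colon X\to\mathcal C(N_R)$, independent of $\delta$, such that
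\begin{itemize}
\item[(i)] $A^c\circ\Phi_0\le k\omega$ on $\bd X$, and $A^c\circ\Phi_0\le k\omega+\eps$ on $X$;
\item[(ii)] every flat continuous map $\Phi\colon X\to\mathcal C(N_R)$ with $\Phi=\Phi_0$ on $\bd X$ satisfies $\sup_XA^c\circ\Phi\ge k\omega+\beta$.
\end{itemize}
\end{proposition}

\subsection{Construction and upper bound}
Let $k$ be large, and let $R$ be large depending on $k$. Define $\rho_k$ and $\eps_k$ by
\[
2\pi\sn\rho_k=\frac{kr_c}2,\qquad \eps_k=k^{-2}+\sup_{M\cap\{r\ge\rho_k-3r_c\}}|\sec_g-\kappa|.
\]
Condition (c3) gives
\begin{equation}\label{eq:keps}
k\eps_k\to0\quad\text{as }k\to\infty.
\end{equation}
By (N2) we may assume that on $N_R\cap\{r\ge\rho_k-3r_c\}$ the sectional curvatures are within $\eps_k$ of $\kappa$, and the injectivity radius exceeds $4r_c$.

Let $\mathcal Y$ be the space of unordered $k$-tuples $\zeta=(\zeta_1,\dots,\zeta_k)$ of complex numbers with $|\zeta_i|\le2r_c$. The elementary symmetric functions identify the space of all unordered $k$-tuples with $\mathbb C^k$. Each non-zero orbit of the scaling $\zeta\mapsto t\zeta$, $t>0$, meets the unit sphere of $\mathbb C^k$ exactly once, and meets $\{\max|\zeta_i|=2r_c\}$ exactly once. Hence $\mathcal Y$ is a closed $2k$-ball with boundary $\{\max|\zeta_i|=2r_c\}$. It follows that
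\[
X=\{\xi\in\R^{n-1}:|\xi|\le1\}\times\mathcal Y\times[\rho_k,2R]
\]
is a cube of dimension $2k+n$. We call $\{\rho=2R\}$ its \emph{top face}, where $\rho$ is the last coordinate.

Given $(\xi,\zeta,\rho)\in X$ and an index $i$ with $\zeta_i\ne0$, let $q_i$ be the point whose polar coordinates about $o_0$ are
\[
r=\rho,\qquad \theta=\Big(\xi,\sqrt{1-|\xi|^2}\,\frac{\zeta_i}{|\zeta_i|}\Big)\in\Sp^n\subset\R^{n-1}\times\mathbb C.
\]
These points lie on a circle of $\bar g$-length at most $2\pi\sn\rho$. By \eqref{eq:coord} they all have the same $y$-coordinate. Define
\[
\Phi_0(\xi,\zeta,\rho)=\bigcup_{\zeta_i\ne0}B_{|\zeta_i|}(q_i).
\]

\begin{lemma}\label{lem:cont}
The map $\Phi_0$ is $\F$-continuous.
\end{lemma}

\begin{proof}
Flat continuity is clear, so it suffices to show that the perimeter is upper semicontinuous. Consider a convergent sequence of parameters. Balls whose radii tend to zero contribute $o(1)$. Group the other balls according to their limit ball. The union of a group is bounded by a radial graph over the limit sphere. Its height is the maximum of finitely many functions tending to zero in $C^1$, so it tends to zero in the Lipschitz norm. The upper limit of the perimeters is therefore at most
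\[
\sum_B\mathcal H^n\Big(\bd B\setminus\bigcup_{B'\ne B}B'\Big),
\]
where $B$ and $B'$ run over the distinct limit balls. Two distinct limit spheres can be tangent only on the geodesic through their centers, so they meet in an $\mathcal H^n$-null set. Hence the sum equals the perimeter of the limit.
\end{proof}

\begin{lemma}\label{lem:upper}
There are $C,\eta_0>0$, independent of $k$ and $R$, such that for large $k$ we have $A^c\circ\Phi_0\le k\omega+Ck\eps_k$ on $X$. Moreover $A^c\circ\Phi_0\le k\omega$ on the top face, and $A^c\circ\Phi_0\le k\omega-\eta_0$ on the rest of $\bd X$.
\end{lemma}

\begin{proof}
We add the balls one at a time. Let $E$ be the union so far, and let $B=B_t(q)$ be the next ball, where $0\le t\le2r_c$. By the Rauch comparison theorem, normal coordinates give a $(1+C\eps_k)$-bi-Lipschitz map from $B$ to a ball of radius $t$ in $\MM$. Let $v(t')$ be the volume of the image of $E\cap B$, so that $0\le t'\le t$. By \eqref{eq:iso} we have $A^c(E\cap B)\ge a(t')-C\eps_k$. Submodularity of the perimeter then gives
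\begin{equation}\label{eq:add}
A^c(E\cup B)-A^c(E)\le A^c(B)-A^c(E\cap B)\le a(t)-a(t')+C\eps_k.
\end{equation}
On the top face the error term is absent, by (N1). Since $a(t')\ge\min\{0,a(t)\}$, we have $a(t)-a(t')\le\omega$, with equality only for $(t,t')=(r_c,0)$. This proves the first two claims.

By compactness there is $\eta_0>0$ such that $a(t)-a(t')\le\omega-2\eta_0$ unless
\begin{equation}\label{eq:good}
|t-r_c|<r_c/4\quad\text{and}\quad t'<r_c/8.
\end{equation}
In view of \eqref{eq:keps}, it remains to show that \eqref{eq:good} fails at some step when the parameter lies on one of the other faces.

This is clear if $\zeta\in\bd\mathcal Y$. Suppose that $|\xi|=1$ or $\rho=\rho_k$, and that all radii exceed $\frac34r_c$. The $k$ centers lie on a circle of $\bar g$-length at most $kr_c/2$, so two of them are at distance at most $r_c$. The corresponding balls contain a common ball of radius $r_c/4$. Hence $t'\ge r_c/8$ when the second of them is added.
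\end{proof}

\subsection{A cycle of configurations}\label{sec:config}
From now on $k$ is a power of two. We define a family $\mathcal P_k$ of $k$-element subsets of $\R^n=\{(y,w)\}$. Let $\mathcal P_1$ consist of the single set $\{0\}$, and put
\[
\mathcal P_{2k}=\Big\{\tfrac14(u+S)\cup\tfrac14(-u+S'):\ u\in\Sp^{n-1},\ S,S'\in\mathcal P_k\Big\}.
\]

\begin{lemma}\label{lem:config}
$\mathcal P_k$ is a closed manifold of dimension $(k-1)(n-1)$. It has exactly one element $S_*$ whose points all have the same $y$-coordinate, and $S_*\subset\{y=0\}$. A tangent vector to $\mathcal P_k$ at $S_*$ along which all points have the same velocity $\dot y$ is zero.
\end{lemma}

\begin{proof}
By induction, each $S\in\mathcal P_k$ has centroid $0$ and lies in the ball of radius $\frac13$. So the two halves of an element of $\mathcal P_{2k}$ have diameter at most $\frac16$, are at distance at least $\frac13$, and have centroids $\pm u/4$. Therefore $\mathcal P_{2k}$ is the quotient of $\Sp^{n-1}\times\mathcal P_k\times\mathcal P_k$ by the free involution $(u,S,S')\mapsto(-u,S',S)$. This gives the first claim.

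If all points have the same $y$-coordinate, then $S=S'=S_*$ by induction, and $u=(0,\pm1)$. Both signs give the same set. If all points of this set have the same $\dot y$, then $\dot S=\dot S'=0$ by induction, and the $y$-component of $\dot u$ vanishes. Since $\dot u\perp u$, it follows that $\dot u=0$.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Proposition \ref{prop:necklace}]
Fix a power of two $k$ so large that Lemma \ref{lem:upper} holds and $Ck\eps_k\le\eps$. This gives (i). We prove (ii) in four steps.

\medskip
\emph{Step 1. Choice of constants.}
Choose $\lambda$ so that the points of $\lambda S$ are at mutual distance at least $6r_c$ for every $S\in\mathcal P_k$. By Lemma \ref{lem:stable} and (N2), there are $z_*\ge\rho_1$ and $\beta_0>0$ such that, for large $R$ and $r(p)\ge z_*$,
\begin{equation}\label{eq:tail}
\E_p(E)\le\omega+\beta_0\quad\Longrightarrow\quad|E\setminus D_{3r_c/2}(p)|\le\frac{\mu_0}{4k}.
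\end{equation}
We may also assume that $e>\omega$ on $M\cap\{r\ge z_*\}$. Choose $\beta>0$ such that $2\beta\le\min\{\beta_0,\mu_0/4,\eta_0\}$, and such that $e\ge\omega+2\beta$ on the compact disc $\{|(y,w)|\le\lambda,\ z=z_*\}$ in the end attached at $o_0$. None of these constants depends on $R$.

For large $R$ the following holds in $N_R$:
\begin{equation}\label{eq:e}
\begin{aligned}
e&\ge\omega-\beta/k&&\text{on }\{r\ge z_*\},\\
e&\ge\omega+2\beta&&\text{on }\big\{|(y,w)|\le\lambda,\ z\in\{z_*,10R-z_*\}\big\}.
\end{aligned}
\end{equation}
Indeed, $e>\omega$ where $z_*\le r\le R-3r_c$, and $e\to\omega$ uniformly on $\{r\ge R-3r_c\}$ as $R\to\infty$. The two discs in the second line are copies of the same disc in $M$.

\medskip
\emph{Step 2. A section of a vector bundle.}
Let $\mathcal Q$ be the compact space of all sets $\p=\{(y_i,w_i,z_i)\}_{i=1}^k\subset N_R$ such that
\[
\{(y_i,w_i)\}_{i=1}^k\in\lambda\mathcal P_k\quad\text{and}\quad z_*\le z_i\le10R-z_*.
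\]
The points of such a set satisfy $r\ge z_*$ and are at mutual $\bar g$-distance at least $6r_c$. The subset $\mathcal Q^\circ$ on which all the inequalities for the $z_i$ are strict is a manifold of dimension $(k-1)(n-1)+k$. Thus
\[
\dim(X\times\mathcal Q^\circ)=k(n+2)+1.
\]

Suppose that $\Phi$ is as in (ii), but $A^c\circ\Phi<k\omega+\beta$ on $X$. Over $X\times\mathcal Q$, consider the vector bundle of rank $k(n+2)$ with fiber $\bigoplus_{p\in\p}(\R\oplus T_pN_R)$. It has the continuous section
\[
F(x,\p)=\big(\sigma_p(\Phi(x))-s(p),\ b_p(\Phi(x))\big)_{p\in\p}.
\]
Let $\mathcal Z$ be the compact set of zeros of $F$ with $\mu(\Phi(x),\p)\le\mu_0$, and let
\[
\mathcal O=\{(x,\p)\in X\times\mathcal Q^\circ:\mu(\Phi(x),\p)<\mu_0\}.
\]
This is a topological manifold with boundary $\bd\mathcal O=\mathcal O\cap(\bd X\times\mathcal Q^\circ)$.

We claim that $\mathcal Z\subset\mathcal O$. At a point of $\mathcal Z$, apply Lemma \ref{lem:several} to $\Omega=\Phi(x)$. Since $\E_p(E_p)\ge e(p)\ge\omega-\beta/k$ for each $p\in\p$, we obtain
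\begin{equation}\label{eq:zero}
A^c(\Omega)\ge k\omega-\beta,\qquad e(p)\le\E_p(E_p)<\omega+2\beta,\qquad\Big|\Omega\setminus\bigcup_pE_p\Big|<2\beta.
\end{equation}
By \eqref{eq:e} this forces $\p\in\mathcal Q^\circ$. By \eqref{eq:tail} it gives $\mu(\Omega,\p)\le\mu_0/2$. This proves the claim.

So $F$ has compact zero set in $\mathcal O$. The pull-back by $F$ of the mod $2$ Thom class is then a compactly supported cohomology class on $\mathcal O$, and it evaluates to zero on $\bd\mathcal O$. We reach a contradiction by showing that $F|_{\bd\mathcal O}$ has exactly one zero, and that this zero is non-degenerate.

\medskip
\emph{Step 3. There is exactly one zero on $\bd\mathcal O$.}
Let $(x,\p)$ be such a zero, and let $\Omega=\Phi_0(x)$. By \eqref{eq:zero} and Lemma \ref{lem:upper}, the point $x$ lies on the top face. For each $p\in\p$ we have $\sigma_p(\Omega)=s(p)>-v(r_c)$, so $\Omega$ meets $D_{2r_c}(p)$. By (N1) the metric on $D_{3r_c}(p)$ is therefore $\bar g$. Hence $\E_p\ge\omega$, with equality only at $D_{r_c}(p)$. Since $A^c(\Omega)\le k\omega$, inequality \eqref{eq:several} forces
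\[
\Omega=\bigcup_{p\in\p}D_{r_c}(p).
\]
These $k$ balls have disjoint closures, so they are the balls in the definition of $\Phi_0(x)$. That is, $|\zeta_i|=r_c$ for all $i$, and $\p=\{q_1,\dots,q_k\}$.

In particular the points of $\p$ have the same $y$-coordinate. By Lemma \ref{lem:config}, $\p$ projects to $\lambda S_*$. Each $z_i>0$ is then determined by the condition $q_i\in\bd D_{2R}(o_0)$. Finally $\xi=0$, and $\zeta$ is determined by $\p$. Conversely, for large $R$ these data do define a zero of $F$ on $\bd\mathcal O$.

\medskip
\emph{Step 4. The zero is non-degenerate.}
At this zero the $\zeta_i$ are distinct and non-zero, so $(\xi,\zeta_1,\dots,\zeta_k)$ are local coordinates on $\bd X$. Label the points of $\p$ so that $p_i=q_i$. Near the zero we have $s(p_i)=0$ and $\Phi_0(x)\cap D_{2r_c}(p_i)=D_{t_i}(q_i)$, where $t_i=|\zeta_i|$. With respect to the center $p_i$, this ball is $D[u_i]$ for a function $u_i$ that depends smoothly on the parameters. At the zero,
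\[
\dot u_i(\theta)=\alpha(r_c)\big(\dot t_i+\langle\dot q_i-\dot p_i,\theta\rangle\big).
\]
By \eqref{eq:moments}, the section $F|_{\bd\mathcal O}$ is smooth near the zero, and its derivative there is
\[
\dot F=\alpha(r_c)\Big(\dot t_i,\ \frac{\dot q_i-\dot p_i}{n+1}\Big)_{i=1}^k.
\]

Suppose that $\dot F=0$. Then $\dot p_i=\dot q_i$, so all the $p_i$ have the same velocity $\dot y$. By Lemma \ref{lem:config}, each $\dot p_i$ is a multiple of $\bd_z$. But $\dot q_i$ is tangent to $\bd D_{2R}(o_0)$, which is transverse to $\bd_z$ where $z>0$. Thus $\dot p_i=\dot q_i=0$. Together with $\dot t_i=0$, this gives $\dot\xi=0$ and $\dot\zeta_i=0$. So the derivative is injective, and it is an isomorphism because the dimensions agree. This is the required contradiction.
\end{proof}

\section{Min-Max Theory}

We assume that $\bd M=\emptyset$ until Section \ref{sec:boundary}.

\subsection{Definitions}

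\begin{definition}\label{def:critical}
An open Caccioppoli set $\Omega$ is \emph{critical} if
\begin{itemize}
\item $\Sigma=\bd\Omega$ is compact and equals the support of the perimeter measure;
\item outside a closed set of Hausdorff dimension at most $n-7$, which is empty if $n\le6$, $\Sigma$ is smooth and almost-embedded with mean curvature $c$ with respect to the outward normal $\nu$;
\item the varifold of $\Sigma$ has bounded generalized mean curvature.
\end{itemize}
The empty set counts as critical. We write $\Sigma^*$ for the smooth embedded part of $\Sigma$.
\end{definition}

The touching set is $(n-1)$-rectifiable \cite[Proposition 2.9]{ZZ}, so $\Sigma^*$ has full measure in $\Sigma$. Consequently, for every smooth vector field $Y$,
\begin{equation}\label{eq:first}
\int_\Sigma\Div_\Sigma Y=c\int_\Sigma\langle Y,\nu\rangle=c\int_\Omega\Div Y.
\end{equation}

Let $N$ be compact, let $X$ be a cube, and let $\Phi_0\colon X\to\mathcal C(N)$ be $\F$-continuous. Consider all sequences of maps $\Phi_i$ that are joined to $\Phi_0$ by $\F$-continuous homotopies whose restrictions to $\bd X$ converge uniformly to the constant homotopy. The min-max value of $\Phi_0$ is
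\[
L(\Phi_0)=\inf_{\{\Phi_i\}}\ \limsup_{i\to\infty}\ \sup_XA^c\circ\Phi_i.
\]

\begin{theorem}[Zhou--Zhu \cite{ZZ}, Zhou \cite{Zhou}; in this form {\cite[Theorem 3.5]{Dey}}]\label{thm:minmax}
Let $N^{n+1}$ be closed, $n\ge2$ and $c>0$. If $L(\Phi_0)>\max\{0,\max_{\bd X}A^c\circ\Phi_0\}$, then there is a critical set $\Omega\subset N$ with $A^c(\Omega)=L(\Phi_0)$.
\end{theorem}

We estimate $L(\Phi_0)$ as follows. Suppose that $L_0>\max_{\bd X}A^c\circ\Phi_0$, and that every flat continuous map $\Phi$ with $\Phi=\Phi_0$ on $\bd X$ satisfies $\sup A^c\circ\Phi\ge L_0$. Then
\begin{equation}\label{eq:L}
L_0\le L(\Phi_0)\le\max_XA^c\circ\Phi_0.
\end{equation}
To see the first inequality, attach the homotopy of $\Phi_i|_{\bd X}$ to $\Phi_i$ as a collar. For large $i$, the supremum of $A^c$ on the collar is less than $L_0$.

\subsection{Behavior at Infinity}
Let $\Omega$ be critical, and let $d$ be the distance to its complement. For $q\in\Sigma^*$ let $x_q(t)=\exp_q(-t\nu)$, and let $\tau(q)$ be the largest $t$ with $d(x_q(t))=t$. Let $J(q,t)$ be the Jacobian of $(q,t)\mapsto x_q(t)$ for $t<\tau(q)$, and set $J=0$ for $t\ge\tau(q)$. By Lemma \ref{lem:lusin}, almost every point of $\Omega$ is $x_q(t)$ for a unique pair with $q\in\Sigma^*$ and $t<\tau(q)$. Hence
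\begin{equation}\label{eq:area}
\int_\Omega f=\int_{\Sigma^*}\int_0^\infty f(x_q(t))\,J(q,t)\,dt\,dq
\end{equation}
for every Borel function $f\ge0$.

Put
\[
j(t)=\frac{\sn(r_c-t)}{\sn r_c}=\cs t-\frac cn\sn t\quad\text{for }0\le t\le r_c,
\]
and $j(t)=0$ for $t\ge r_c$. Then
\begin{equation}\label{eq:j}
\int_{r_c-s}^{r_c}j^n\,dt=\frac{v(s)}{\alpha(r_c)}\quad(0\le s\le r_c),\qquad c\int_0^{r_c}j^n\,dt=1-\frac\omega{\alpha(r_c)}.
\end{equation}
We use the Heintze--Karcher comparison \cite{HK} in the following form. Let $\eps>0$ and $t\le\min\{\tau(q),2r_c\}$. If the sectional curvatures along $x_q([0,t])$ are sufficiently close to $\kappa$, depending on $\eps$, then
\begin{equation}\label{eq:HK}
t\le r_c+\eps\quad\text{and}\quad J(q,t)\le j(t)^n+\eps.
\end{equation}

\begin{lemma}\label{lem:quant}
Let $g_i\to\bar g$ in $C^2$ on compact subsets of $\MM$. Let $\Omega_i$ be critical for $g_i$, contained in a fixed ball, and of bounded perimeter. Then $\dist(A^c_{g_i}(\Omega_i),\omega\Z)\to0$.
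\end{lemma}

\begin{proof}
It suffices to argue along a subsequence, so assume that $P(\Omega_i)\to l\,\alpha(r_c)$ for some real number $l\ge0$. Let $f=\cs r$ and $Y=\sn(r)\,\bd_r$. Then $\bar\nabla Y=f\,\mathrm{Id}$ and $\bar\nabla f=-\kappa Y$. By \eqref{eq:first},
\[
\frac nc\int_{\Sigma_i}f=\int_{\Sigma_i}\langle Y,\nu\rangle+o(1)=(n+1)\int_{\Omega_i}f+o(1).
\]
Along the normal geodesics we have $f(x_q(t))=f(q)\cs t+\kappa\langle Y,\nu\rangle\sn t+o(1)$. Since $\cs+\frac{\kappa n}c\sn=-\frac ncj'$ on $[0,r_c)$, it follows that
\begin{align*}
\int_{\Sigma_i^*}\int_0^{r_c}f(x_q(t))\,j^n\,dt\,dq&=-\frac nc\int_0^{r_c}j'j^n\,dt\int_{\Sigma_i}f+o(1)\\
&=\frac n{c(n+1)}\int_{\Sigma_i}f+o(1)=\int_{\Omega_i}f+o(1).
\end{align*}
Compare this with \eqref{eq:area}. The function $f$ is bounded and at least $1$, while \eqref{eq:HK} gives $\tau\le r_c+o(1)$ and $J\le j^n+o(1)$. Therefore
\begin{equation}\label{eq:equality}
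\int_{\Sigma_i^*}\int_0^\infty|J-j^n|\,dt\,dq\to0.
\end{equation}
By \eqref{eq:area} and \eqref{eq:j}, this implies
\begin{equation}\label{eq:levels}
|\{d_i>r_c-s\}|\to l\,v(s)\qquad\text{for }0<s\le r_c.
\end{equation}
In particular $|\Omega_i|\to l\,v(r_c)$ and $A^c(\Omega_i)\to l\omega$.

It remains to show that $l$ is an integer. After passing to a subsequence, $d_i$ converges uniformly to a compactly supported $1$-Lipschitz function $d_\infty\le r_c$. Let $Z=\{d_\infty=r_c\}$. Given finitely many points of $Z$, take $s$ so small that the balls of radius $s$ about them are disjoint. Every compact subset of these balls lies in $\{d_i>r_c-s\}$ for large $i$. So \eqref{eq:levels} gives $\#Z\le l$.

Conversely, let $0<\eps<r_c/2$. By \eqref{eq:equality}, the set $\{q:\tau(q)\le r_c-\eps\}$ has area $o(1)$, so the segments starting from it cover a set of volume $o(1)$. Each of the other segments contains a point where $d_i=r_c-\eps$. For large $i$ it therefore lies in the closed $(r_c+\eps)$-neighborhood of $\{d_\infty\ge r_c-2\eps\}$. Hence this neighborhood has volume at least $l\,v(r_c)$. Letting $\eps\to0$ gives $l\,v(r_c)\le\#Z\cdot v(r_c)$. Thus $l=\#Z$.
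\end{proof}

\begin{proposition}\label{prop:split}
There is $\rho_0>r_0$ with the following property. Let $\Lambda,\eta>0$, let $R$ be large depending on $\Lambda$ and $\eta$, and let $\Omega\subset N_R$ be critical with $A^c(\Omega)\le\Lambda$. Then one of the following holds.
\begin{itemize}
\item[(i)] $\Omega$ contains $\{r>\rho_0\}$.
\item[(ii)] $\Omega=\Omega'\cup\Omega''$, where $\Omega'$ and $\Omega''$ are critical sets with disjoint closures, $\Omega'\subset\hat M_{R/2}$, and $\dist(A^c(\Omega''),\omega\Z)\le\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\eps\in(0,r_c/2)$ with $2cr_c\eps\le\omega/(2\alpha(r_c))$. By (N2), we can choose $\rho_0$ so that \eqref{eq:HK} holds for all segments that meet $\{r\ge\rho_0\}$. By \eqref{eq:area}, the open set $\{r>\rho_0,\ \frac32r_c<d<2r_c\}$ has measure zero, so it is empty. Since $\{r>\rho_0\}$ is connected, either $d\ge2r_c$ on all of it, or $d\le\frac32r_c$ on all of it. The first case gives (i).

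In the second case, \eqref{eq:area}, \eqref{eq:j} and \eqref{eq:HK} give
\[
c\,|\Omega\cap\{r>\rho_0\}|\le\Big(1-\frac\omega{2\alpha(r_c)}\Big)P(\Omega).
\]
Since $A^c(\Omega)\le\Lambda$, we obtain an area bound that does not depend on $R$:
\[
\frac\omega{2\alpha(r_c)}\,P(\Omega)\le\Lambda+c\,|\hat M_{\rho_0}|.
\]
By the monotonicity formula, each unit ball centered on $\Sigma\cap\{r\ge R/8\}$ contains a definite amount of area. Also, every point of $\overline\Omega\cap\{r\ge R/4\}$ lies within distance $2r_c$ of $\Sigma$. So the latter set is covered by at most $C$ balls of radius $C$, where $C$ does not depend on $R$.

For large $R$, it follows that some level set $\{r=\rho\}$ with $R/4\le\rho\le R/2$ misses $\overline\Omega$. Let $\Omega'=\Omega\cap\{r<\rho\}$ and $\Omega''=\Omega\cap\{r>\rho\}$. The covering splits $\Omega''$ into a bounded number of critical sets with disjoint closures, bounded diameter and bounded perimeter. By (N2) and Lemma \ref{lem:quant}, the distance from the energy of each piece to $\omega\Z$ tends to zero uniformly as $R\to\infty$. This gives (ii).
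\end{proof}

\subsection{Solutions to the Approximate Problems}\label{sec:solutions}
By a \emph{solution} we mean a hypersurface in $M$ with the properties asserted in Theorem \ref{thm:main}. Let $\mathcal A$ be the set of values of $A^c$ on bounded critical subsets of $\hat M$. Such a subset is determined by its boundary. So $\mathcal A$ is finite if there are only finitely many solutions, and $\mathcal A=\{0\}$ if there are none. We write $L_\delta(\Phi_0)$ for the min-max value in $(N_R,g_{R,\delta})$.

\begin{proposition}\label{prop:values}
Suppose that there are at most finitely many solutions. Let $\Lambda,\eta>0$, and let $R$ be large depending on $\Lambda$ and $\eta$. Suppose that $\Phi_0\colon X\to\mathcal C(N_R)$ satisfies
\[
\max\Big\{0,\max_{\bd X}A^c\circ\Phi_0\Big\}<L_\delta(\Phi_0)\le\Lambda\qquad\text{for all }\delta\in[0,1/R].
\]
Then $\dist(L_\delta(\Phi_0),\mathcal A+\omega\Z)\le\eta$ for some $\delta$.
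\end{proposition}

\begin{proof}
For each $\delta$, Theorem \ref{thm:minmax} gives a critical set $\Omega_\delta$ at the level $L_\delta=L_\delta(\Phi_0)$. If one of these sets satisfies alternative (ii) of Proposition \ref{prop:split}, we are done. Otherwise $U_\delta=N_R\setminus\overline{\Omega_\delta}$ lies in $\hat M_{\rho_0}$ for every $\delta$, and
\begin{equation}\label{eq:complement}
L_\delta+c\,|N_R|_{g_{R,\delta}}=P(U_\delta)+c\,|U_\delta|.
\end{equation}

Suppose that $n\ge7$. The part of $\bd U_\delta$ in each copy of $M$ is a solution or is empty. So the right-hand side is bounded independently of $R$, while the left-hand side tends to infinity with $R$. This is a contradiction.

Suppose that $n\le6$. By Lemma \ref{lem:sard}, the right-hand side takes its values in a Lebesgue null set. The class of competitors in the definition of $L_\delta$ does not depend on $\delta$. For fixed $R$, the sets with $A^c\le\Lambda+1$ have bounded perimeter, so their energies are uniformly Lipschitz in $\delta$. Hence the left-hand side of \eqref{eq:complement} is continuous in $\delta$. Between $\delta=0$ and $\delta=1/R$ it increases by at least $c(n+1)v(R)/R-\Lambda$, which is positive for large $R$. Its range therefore contains an interval, and this is again a contradiction.
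\end{proof}

\subsection{Proof of the Main Theorems}\label{sec:proof}
\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:infinite} and \ref{thm:hyp}]
We may assume that there are at most finitely many solutions. Under this assumption we must show that $\omega_c(M)<\omega$ and that a solution exists.

\medskip
\emph{Step 1. We have $\omega_c(M)<\omega$.}
Suppose instead that $\omega_c(M)=\omega$. By Lemma \ref{lem:dichotomy} and the finiteness assumption, $e>\omega$ outside a compact set. The set $\mathcal A+\omega\Z$ is discrete and periodic. So there is $\eps>0$ such that it misses the interval $(k\omega,k\omega+3\eps)$ for every integer $k$.

Take $k$, $\beta$ and $\Phi_0$ from Proposition \ref{prop:necklace}. By \eqref{eq:L},
\[
\max_{\bd X}A^c\circ\Phi_0\le k\omega<k\omega+\beta\le L_\delta(\Phi_0)\le k\omega+\eps
\]
for all large $R$ and all $\delta$. Since $k$ and $\beta$ do not depend on $R$, this contradicts Proposition \ref{prop:values} with $\Lambda=k\omega+\eps$ and $\eta=\beta/2$.

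\medskip
\emph{Step 2. There is a solution.}
By Step 1 there is a mountain pass path $\Phi_0$ in $M$ whose maximum $\Lambda$ is less than $\omega$. For large $R$ we regard it as a path in $N_R$. Choose $v_1\le v_0$ such that $c_It^{n/(n+1)}>ct$ for $0<t\le v_1$. By (N3) we have $|\Phi_0(1)|>v_1$. So every flat continuous path with the same endpoints contains a set of volume $v_1$. By (N3) and \eqref{eq:L},
\[
0<c_Iv_1^{\frac n{n+1}}-cv_1\le L_\delta(\Phi_0)\le\Lambda<\omega.
\]
These bounds do not depend on $R$ or $\delta$. Proposition \ref{prop:values}, applied with a small $\eta$, shows that $\mathcal A+\omega\Z$ meets $(0,\omega)$. Hence $\mathcal A\ne\{0\}$, and there is a solution.
\end{proof}

\subsection{Manifolds with Boundary}\label{sec:boundary}
When $\bd M\neq\emptyset$, Theorem \ref{thm:minmax} is replaced by the free boundary theory of Sun, Wang and Zhou.

\begin{theorem}[{\cite{SWZ}; see also \cite[Section 4.2.3]{MZ}}]\label{thm:SWZ}
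Let $(N^{n+1},g)$ be compact with boundary, $3\le n+1\le7$, and suppose that $L(\Phi_0)>\max\{0,\max_{\bd X}A^c\circ\Phi_0\}$. Then there are metrics $g_i\to g$ and functions $h_i\to c$, both converging smoothly, and open sets $\Omega_i$ with the following properties.
\begin{itemize}
\item[(a)] The relative boundary $\Sigma_i$ of $\Omega_i$ is a smooth, almost-embedded, free boundary hypersurface with $g_i$-mean curvature $h_i$ and index at most $\dim X$. Moreover $P_{g_i}(\Omega_i)-\int_{\Omega_i}h_i\to L(\Phi_0)$.
\item[(b)] If $\Sigma_i'$ is a non-empty union of components of $\Sigma_i$, then a subsequence converges in Hausdorff distance to a compact, almost-embedded, free boundary hypersurface of constant mean curvature $c$.
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 3.11]{SWZ}, applied to generic pairs $(g_i,h_i)$. Part (b) is the compactness theorem of \cite{SWZ} for bounded area and index. That paper is written for generic prescribing functions. That its arguments also apply to a positive function such as $c$ is observed and used in \cite[Section 4.2.3]{MZ}, and in (b) we rely on it in the same way. Only Theorem \ref{thm:boundary} depends on Theorem \ref{thm:SWZ}.

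\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Suppose that $M$ contains no hypersurface as in the statement. We claim that the conclusion of Proposition \ref{prop:values} holds with $\mathcal A=\{0\}$ and $\delta=0$.

Apply Theorem \ref{thm:SWZ} in $(N_R,g_{R,0})$. In the proofs of Lemma \ref{lem:quant} and Proposition \ref{prop:split}, the geometry of the hypersurface is used only in $\{r\ge\rho_0-3r_c\}$, away from $\bd N_R$. Moreover, the metric and the equation $H=c$ enter only up to errors that tend to zero as $R\to\infty$. So Proposition \ref{prop:split} applies to $\Omega_i$, with the functional in (a), once $g_i$ and $h_i$ are within $1/R$ of $g_{R,0}$ and $c$ in $C^2$.

Suppose that for infinitely many $i$ either alternative (i) holds, or alternative (ii) holds with $\Omega'\ne\emptyset$. Then $\Sigma_i$ has a component in $\hat M_{R/2}$, and (b) produces a hypersurface of the excluded kind. Hence (ii) holds with $\Omega'=\emptyset$ for all large $i$. Letting $i\to\infty$ proves the claim.

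Sections 2 and 3 allow a boundary, so both steps of Section \ref{sec:proof} now apply with $\mathcal A=\{0\}$. The second step shows that $\omega\Z$ meets $(0,\omega)$, which is absurd.
\end{proof}

\appendix
\section{Two lemmas on null sets}

\subsection{Normal segments from the singular set}

\begin{lemma}\label{lem:lusin}
Let $\Omega$ be critical. Then the set of points of $\Omega$ that have a nearest point on $\Sigma$ belonging to $S=\Sigma\setminus\Sigma^*$ has measure zero.
\end{lemma}

\begin{proof}
Recall that $\mathcal H^n(S)=0$. If $n\le6$, the claim follows because the normal exponential map of each sheet is smooth.

In general, embed the ambient manifold isometrically in some $\R^{d}$. Then $\Sigma$ is the support of an integral $n$-varifold in $\R^d$ with bounded mean curvature. Santilli \cite{San} proved that the normal bundle of such a set satisfies the Lusin (N) condition. Since $\mathcal H^n(S)=0$, this means that
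\[
\mathcal N'=\{(q,u)\in S\times\Sp^{d-1}:\dist_{\R^d}(q+tu,\Sigma)=t\text{ for some }t>0\}
\]
is $\mathcal H^{d-1}$-null.

Let $\mathcal N$ be the set of pairs $(q,u)$ such that $q\in S$ and $u$ is the initial unit vector of a Riemannian segment that minimizes the distance from $\Sigma$. For such a pair a small geodesic ball touches $\Sigma$ at $q$, so $\langle q'-q,u\rangle\le C|q'-q|^2$ for all $q'\in\Sigma$. An inequality of the same form holds for $u+u'$, whenever $u'$ is normal to the ambient manifold at $q$. Hence $(q,(u+u')/|u+u'|)\in\mathcal N'$. So $\mathcal N'$ locally contains a diffeomorphic image of $\mathcal N\times\R^{d-n-1}$, and Eilenberg's inequality gives $\mathcal H^n(\mathcal N)=0$. The image of $\mathcal N\times\R$ under $(q,u,t)\mapsto\exp_q(tu)$ is therefore null.
\end{proof}

\subsection{Critical values}

\begin{lemma}\label{lem:sard}
Let $\bd M=\emptyset$. Consider the open sets $U\subset\hat M_{\rho_0}$ bounded by a smooth, closed, almost-embedded hypersurface of mean curvature $-c$ with respect to the outward normal of $U$. The numbers $P(U)+c|U|$ form a Lebesgue null set.
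\end{lemma}

\begin{proof}
Solving a Dirichlet problem gives a smooth vector field $Y$ on $\hat M_{\rho_0+1}$ with $\Div Y=1$. For an immersion $\iota$ of a closed $n$-manifold $\Gamma$ with unit normal $\nu$, put
\[
\mathcal B(\iota)=\operatorname{Area}(\iota)+c\int_\Gamma\langle Y,\nu\rangle.
\]
Each $U$ in the statement gives a critical point $\iota$ of $\mathcal B$ with $\mathcal B(\iota)=P(U)+c|U|$.

Up to reparametrization, the immersions near $\iota$ are normal graphs of small functions $u\in C^{2,1/2}(\Gamma)$. The equation $H(u)+c=0$ has a Fredholm linearization. Project the equation onto the range of this linearization. The implicit function theorem then shows that all small solutions lie in a smooth finite-dimensional submanifold of $C^{2,1/2}(\Gamma)$. They are critical points of the restriction of the smooth function $\mathcal B$ to this submanifold, so their values form a null set by Sard's theorem.

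There are only countably many closed manifolds $\Gamma$ up to diffeomorphism, and the space of smooth co-oriented immersions of each is second countable. So countably many such neighborhoods cover all the critical points.
\end{proof}

\end{document}
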